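# The 2-parity conjecture for abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the parity of the $2^\infty$-Selmer rank of an abelian variety over a number field is given by its global root number. There is no hypothesis on the field, the dimension, the reduction types or the Tate–Shafarevich group. The same holds for every pure geometric symplectic 2-adic Galois representation. For a semistable hyperelliptic curve, the parity can therefore be read off from its semistable types and their Frobenius actions.

## 1. Introduction

Let $A$ be an abelian variety over a number field $K$, for instance the Jacobian of a curve $y^2=f(x)$. The Birch–Swinnerton-Dyer conjecture turns the local invariants of $A$ into a global prediction: the rank of $A(K)$ is even exactly when the product $w(A/K)$ of the local root numbers is $1$. The 2-parity conjecture is the same statement for $\mathrm{rk}_2(A/K)$, the corank of the $2^\infty$-Selmer group.

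### 1.1. Parity

**Theorem 1.1 (2-parity).** *For every abelian variety $A$ over every number field $K$,*
$$(-1)^{\mathrm{rk}_2(A/K)}=w(A/K).$$

**Corollary 1.2.** *If the 2-primary part of the Tate–Shafarevich group of $A/K$ is finite, then $(-1)^{\mathrm{rk}\,A(K)}=w(A/K)$.*

Theorem 1.1 is the case $V=V_2A$ of the next result, which also covers twists of $A$ by orthogonal Artin representations.

**Theorem 1.3.** *Let $V$ be a 2-adic representation of $G_K$ with an alternating isomorphism $V\cong V^\vee(1)$. Suppose that $V$ is finitely ramified, de Rham above 2, and pure at every finite place. Then $(-1)^{\dim H^1_f(K,V)}=w(V)$.*

Both sides are unchanged by induction to $\mathbb Q$. Over $\mathbb Q$ we have $w(V)=\varepsilon_\infty\prod_\ell\varepsilon_\ell$, where $\varepsilon_\infty$ is $-1$ raised to the sum of the positive Hodge–Tate weights.

### 1.2. Hyperelliptic curves

Dokchitser, Dokchitser, Maistret and Morgan [DDMM] attach a homology lattice $\Lambda$ to each semistable type with an automorphism, and compute it from the cluster picture. At a semistable place the local root number is $(-1)^{\mathrm{rk}\,\Lambda^{\mathrm{Frob}}}$.

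**Corollary 1.4.** *If $C/K$ is a semistable hyperelliptic curve of genus $g$, then*
$$\mathrm{rk}_2(\mathrm{Jac}\,C/K)\equiv g\cdot\#\{v\mid\infty\}+\sum_{v\nmid\infty}\mathrm{rk}\,\Lambda_v^{\mathrm{Frob}}\pmod 2.$$

For example, take a genus 2 curve over $\mathbb Q$ whose bad primes all have type $1_n^{\pm}$. Its Selmer rank has the parity of the number of primes of type $1_n^+$.

### 1.3. Method

We factor $(-1)^{\dim H^1_f}w(V)$ as $d(V)\lambda(V)$, where $\lambda$ is local at 2 and $d$ makes sense without any de Rham condition. Three results then give $d=1$.

- The sign $d(V)$ depends only on the semisimplification of $V$ modulo 2 (Theorem 4.1).
- It is 1 for suitable automorphic representations over totally real fields (Theorem 5.1).
- Up to an odd multiple, their inductions generate all residual classes (Theorem 6.1 and §7).

Once $d=1$, Hilbert modular forms show that $\lambda=1$.

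**Related work.** For elliptic curves, 2-parity is due to Monsky over $\mathbb Q$. Over totally real fields it follows from work of T. and V. Dokchitser, Nekovář and Green–Maistret. In higher dimension, Morgan treated hyperelliptic Jacobians over quadratic extensions under local hypotheses, and V. Dokchitser–Maistret treated abelian surfaces with a Richelot isogeny, again under local hypotheses. Assuming finiteness of Tate–Shafarevich groups, V. Dokchitser, Green, Konstantinou and Morgan gave a local formula for the rank parity of Jacobians. The preprint arXiv:2612.48326 obtains the parity conjecture for semistable principally polarised surfaces by invoking that finiteness, which we do not use. For odd $p$, relative parity theorems are proved in rank two in [BKNO], and for Panchishkin representations with $\mu=0$ in [GJS].

Our orientation extends the local sign decomposition of [BKNO], using bases that occur in work of Colmez and Nakamura. The congruence in §5 follows the idea of Bellaïche–Chenevier and Skinner–Urban. In §6 we use Neukirch's two-prime trick, in the spirit of Fakhruddin–Khare–Patrikis, together with Harris's tensor product trick and the lifting method of Khare–Wintenberger. The use of deep congruences in automorphy lifting goes back to Khare; compare [Th, DT].

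We rely on Arthur's classification, whose last inputs are supplied by [AGIKMS, HD], and on one theorem from the preprint [Th].

### 1.4. Layout

In §2 we set up patching. The signs $d$ and $\lambda$ are defined in §3. The three results above are proved in §§4–6 and combined in §7.

### 1.5. Notation

| | |
|---|---|
| $E,\mathcal O,\varpi$ | a finite extension of $\mathbb Q_2$ (enlarged freely), its integers, a uniformiser |
| $\chi,\ \omega$ | the cyclotomic character (Hodge–Tate weight 1), and its sign modulo 4 |
| $\kappa$ | an even square root of $\chi\omega$, congruent to 1 modulo 2 |
| $T^\dagger,\ \bar T$ | $T^\vee(1)$, and the semisimple reduction of $T$ |
| $h_f$ | $\dim H^1_f$ |
| $S_n$ | the special Weil–Deligne representation of dimension $n$ |

*Symplectic* representations have dimension $2m$, and multiplier $\chi$ unless another is named. A representation is *big* if the Zariski closure of its image contains $\mathrm{Sp}_{2m}$. It is *Steinberg* at $v$ if it is a twist of $S_{2m}$ there. A matrix is *regular* if its eigenvalues are distinct.

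We often use Solomon's theorem: for a finite group, an odd multiple of the trivial character is an integral combination of characters $\mathrm{Ind}_H1$ with $H=C\rtimes P$, where $C$ is cyclic of odd order and $P$ is a 2-group.

## 2. Background on patching

### 2.1. Patched Galois groups

Fix a number field $F$ and a finite set $S$ of places containing those above $2\infty$. Fix also a finite Galois extension $\tilde F$, unramified outside $S$, that trivialises the residual representations in use. Limits over $n$ are taken along a non-principal ultrafilter.

A *TW place* is a sequence $q=(q_n)$ of places whose norms tend to 1 in $\mathbb Z_2$. For a finite set $Q$ of these, let $G_{Q,n}$ be the Galois group over $F$ of the maximal pro-2 extension of $\tilde F$ unramified outside $S$ and the $q_n$. These groups have boundedly many generators, so they are quotients of one finitely generated virtually pro-2 group $\mathfrak F$. Let $G_Q$ be the inverse limit of the finite quotients of $\mathfrak F$ that factor through most $G_{Q,n}$.

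Each $q\in Q$ gives commuting Frobenius and inertia elements $\phi_q,\sigma_q$. Killing the $\sigma_q$ gives the ordinary Galois group $G_\emptyset$. By Chebotarev, every element of $\ker\chi$ is the Frobenius of a new TW place. Poitou–Tate duality, the Greenberg–Wiles formula and obstruction theory pass to the limit. For this formalism see [Sw, DT].

### 2.2. Patched Hecke algebras

**Lemma 2.1.** *Let $P=\mathcal O[[s_1,\dots,s_a,x_1,\dots,x_b]]$. Let $M_n$ be $P$-modules that are finite free over $\mathcal O[s]/((1+s_i)^{2^{k_n}}-1)$, where $k_n\to\infty$. Let $I$ be the ideal of limits of elements of $\mathrm{Ann}\,M_n$. Let $y:P\to\mathcal O$ be a limit of maps through which $\mathcal O$ is a quotient of $M_n$, and suppose that $\dim(P/I)_y\le a$.*

*Then $\mathrm{Spec}\,P/I$ has a component $Z\ni y$ of dimension $a+1$ with the following property. If $s'$ is a subset of the $s_i$, $u_nM_n\subset(s')M_n$ and $u_n\to u$, then $u$ vanishes on $Z\cap\{s'=0\}$.*

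*Proof.* The Koszul complex of the $x_i$ gives a free resolution of $M_n$ of length $b$ over $P/((1+s_i)^{2^{k_n}}-1)$. Take ultraproducts modulo $\mathfrak m_P^j$, and then the limit over $j$. We obtain a complex $\mathcal F$ of completed free $P$-modules in degrees $0,\dots,b$. Homotopies pass to the limit, so $I$ acts null-homotopically on $\mathcal F$, and so does $u$ on $\mathcal F/(s')$.

The fibre of $\mathcal F$ at $y$ is not exact. Choose a minimal prime $\mathfrak q\subset\ker y$ among those with inexact fibre. It contains $I$, so its height is at least $b$. By minimality, the homology of $\mathcal F_{\mathfrak q}$ is $\mathfrak q$-power torsion. If $H_i$ is its top nonzero homology, then the socle of $H_i$ is the homology of the fibre in degree $i+\mathrm{ht}\,\mathfrak q$. Hence $\mathrm{ht}\,\mathfrak q=b$, and $\mathcal F_b/\mathfrak q$ contains a nonzero cycle $v$.

Put $Z=V(\mathfrak q)$. The coordinates of $v$ generate a nonzero ideal $\mathfrak a\subset P/\mathfrak q$. For every $\mathfrak p\in Z$, the cycle $v$ is nonzero in $\mathcal F_b\otimes\mathfrak a\otimes k(\mathfrak p)$. So the fibre at $\mathfrak p$ is inexact. If $s'\subset\mathfrak p$, this forces $u\in\mathfrak p$. ∎

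In applications, $M_n$ is dual to a space of forms on a definite group, with hyperspecial level above 2. The $1+s_i$ are diamond operators. We shrink the diamond groups by a bounded amount so that $-1$ and all finite stabilisers map trivially to them; this gives freeness. The ring $P$ surjects onto the pseudo-deformation ring of $\mathfrak F$ with the diamonds adjoined. Diamonds are eigenvalues of inertia, so $Z$ is finite over its image in the pseudo-deformation space, which we also call $Z$. An *open condition* is the non-vanishing of an element of $P$.

Let $\mathbb T_n$ be the Hecke algebra, and let $B_n$ be the image of $\mathbb T_n[G_{Q,n}]$ in the product of the Galois representations of the eigenforms. By Cayley–Hamilton, $B_n$ has boundedly many module generators. Its finite quotients are quotients of crystalline lattices with fixed weights, so their limits are crystalline by Liu's theorem [Li]. In particular, near an irreducible point, $\mathrm{Spec}\,P/I$ parametrises crystalline deformations.

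### 2.3. Lifting families

Let $H$ be $\mathrm{GSp}_{2m}$, or the group $\mathcal G_r$ of Clozel–Harris–Taylor that governs polarised representations of a CM field. Fix the multiplier, and let $\mathfrak g$ be $\mathfrak{sp}_{2m}$ or $\mathfrak{gl}_r$. We use two *shapes* of ramification at a TW place, each with one parameter $y$:

- (a) $\sigma=1+y\phi$, for $\mathcal G_r$. Put $\nu(\phi)=\phi$.
- (b) $\sigma=(1+y)^{\nu(\phi)}$, where $\nu(\phi)=e_\alpha-e_{\alpha^{-1}}$. Here $\alpha\neq1$ is a fixed residual eigenvalue, and $e_\alpha$ is the corresponding projector of $\phi$.

**Lemma 2.2.** *Let $A$ be a flat, topologically finitely generated $\mathcal O$-algebra, let $J$ be an ideal with $A/J$ flat, and let $r:G_Q\to H(A/2^N)$. Suppose that*

1. *some $z$ has $r(z)$ scalar and $\chi(z)\not\equiv1\bmod 2^C$;*
2. *there are $g_i\in\ker\chi$ such that the $A$-span of the $\nu(r(g_i))$ contains $2^C\mathfrak g$.*

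*If $N$ is large in terms of $C$, there is a finite set $Q'$ of TW places with the following property. Suppose we are given a lift of $r$ over $A/J$ to $G_{Q\cup Q'}$, of the chosen shape at $Q'$, and compatible local lifts over $A$ at $S\cup Q$. Then it extends to a representation over $A$ that is congruent to $r$ modulo $2^{N-2C}$, has that shape at $Q'$, and is conjugate to the local lifts by elements $\equiv1\bmod 2^{N-2C}$.*

*Proof.* Let $G_0$ be the subgroup on which $r$ is scalar and $\chi$ is trivial. The quotient $G_Q/G_0$ is 2-adic analytic, so $G_0$ has finitely many normal generators $h_j$, among which we include 1. Take $Q'$ with Frobenius elements $g_ih_j$.

By Poitou–Tate duality, the obstruction group with coefficients in an $A/2^{2C+1}$-module $I$ is dual to a group of classes $f\in H^1(G_Q,(\mathfrak g\otimes I)^\vee(1))$. These classes satisfy $f(g_ih_j)\perp\nu(r(g_i))\otimes I$. By (2), $2^Cf$ vanishes on every $h_j$, so it is inflated from $G_Q/G_0$. There $z$ is central, so $2^{2C}f=0$ by (1).

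Suppose the problem is solved modulo $2^kJ$. Reduce modulo $2^{k-2C}J$ and try to lift modulo $2^{k+1}J$. The obstruction is $2^{2C}$ times the obstruction to passing from $2^kJ$ to $2^{k+2C+1}J$, so it vanishes. Now iterate. ∎

**Remark 2.3.** The $r(\phi_q)$ are scalar multiples of the $r(g_i)$. The $\phi_q$ may be perturbed slightly, and $Q'$ may be enlarged. The same $Q'$ serves for any smaller $N$ that is still large in terms of $C$. The proof also shows that the dual Selmer group of $\mathfrak g$ over $E$ vanishes at the $\mathcal O$-points of the lifts.

## 3. Orientations

Let $D$ be a symplectic $(\varphi,\Gamma)$-module over the Robba ring $\mathcal R$ of $\mathbb Q_2$, with $H^0(D)=0$. Then $H^1(D)$ is a quadratic space of dimension $2m$. Its Lagrangians fall into two classes, distinguished by $[L:L']=(-1)^{\dim L/(L\cap L')}$.

**Theorem 3.1.** *One can choose a class $o(D)$ for every such $D$ so that:*

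1. *$o$ is compatible with orthogonal sums;*
2. *$[L:o(D)]$ is constant in connected rigid families of pairs $(D,L)$;*
3. *if $D=D_1\oplus D_1^\dagger$, with $D_1$ de Rham or of rank one and $\det D_1=\mathcal R(\delta)$, then $[H^1(D_1):o(D)]=(-1)^m\delta(-1)$.*

*Proof.* **Step 1: a basis.** Let $D$ be any $(\varphi,\Gamma)$-module over an affinoid algebra $A$. Write $\det D=\mathcal R(\delta)\otimes\Delta$, with $\Delta$ invertible over $A$, and put $\mathcal L_2(D)=\det R\Gamma(D)\otimes\Delta$.

The even characters $\eta$ of $\Gamma=\mathbb Z_2^\times$ form the disc $|u-1|<1$, where $u=\eta(5)$. The lines $\det R\Gamma(D(\eta))^{-1}$ form a line bundle $\mathcal H$ on it. Near the boundary, $\varphi-1$ identifies $\mathcal H$ with the determinant of the vector bundle $D^{\psi=0}$ [KPX, §§3.1, 4.3, 4.4].

Fix an annulus $I=\{r\le v(X)\le4r\}$ with $r$ small. Locally on $\mathrm{Sp}\,A$, choose a basis $(e_j)$ of $D$ over $I$ whose wedge generates $\Delta$. Put $\gamma_n=1+2^n\in\Gamma$. The module $D^{\psi=0}$ is induced from $(1+X)\varphi^nD$, on which $\gamma_n-1$ acts as $(1+X)\gamma_n-1$ does on $D$. Over $I$ this operator is $X+O(2^n)$.

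It follows that for large $n$ the $(1+X)\varphi^n(e_j)$ are a basis of $D^{\psi=0}$ over the annulus $\eta(\gamma_n)-1\in I$. Changing $(e_j)$ by a matrix $U(X)$ changes this basis by $U(\gamma_n-1)+O(2^n)$. This applies to the matrix of $\varphi$ too. So the trivialisations
$$\delta(2)^{-n}\bigwedge\nolimits_j(1+X)\varphi^n(e_j)$$
of $\mathcal H$ depend only on $\bigwedge e_j$, and agree on consecutive annuli, up to factors $1+O(2^n)$.

Use the $n$-th trivialisation to glue $\mathcal H$ to the trivial bundle on the rest of $\mathbb P^1_u$. The resulting bundle has a unique section with no zeros or poles on $\mathbb A^1$ and leading coefficient 1 at $\infty$. By Birkhoff factorisation, its values at $u=1$ converge as $n\to\infty$. The limit gives a basis $z(D)$ of $\mathcal L_2(D)$. It commutes with base change. Adapted bases show that it is multiplicative in exact sequences.

**Step 2: duality.** Tate duality gives a unit $\beta(D)=\langle z(D),z(D^\dagger)\rangle$, which is analytic in families and multiplicative. We claim that, for de Rham or étale $D$,
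$$\beta(D)=\beta(1)^{\mathrm{rk}\,D}\,b(\delta)\tag{3.1}$$
for a continuous homomorphism $b$ on the group of characters of $\mathbb Q_2^\times$.

In rank one, $\beta$ is a unit on the character variety. It is therefore a locally constant power of $\delta(2)$ times a bounded function of $\delta|_{\mathbb Z_2^\times}$. The two triangulations of a crystabelline module give
$$\beta(\alpha x^i)\beta(\alpha'x^j)=\beta(\alpha'x^i)\beta(\alpha x^j)$$
for smooth $\alpha,\alpha'$. So the exponent of $\delta(2)$ is constant, and it is zero because $\beta(D)=\beta(D^\dagger)$. A nonzero bounded function on a disc has finitely many zeros, so the same relation shows that $b=\beta/\beta(1)$ is a homomorphism.

This proves (3.1) for trianguline $D$. It follows for étale $D$, since crystalline points are Zariski dense in local deformation spaces [BIP]. A de Rham module is an iterated extension of ones with irreducible Weil–Deligne representation. Each of these is an unramified twist of an étale module, and (3.1) is analytic in the twist. This proves the claim.

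**Step 3.** For symplectic $D$, the form trivialises $\Delta$. By (3.1) there is a constant $c$ such that $c^{-m}z(D)$ is the basis of $\det R\Gamma(D)$ attached to one of the two classes of Lagrangians. Call that class $o(D)$. This defines $o$ for trianguline, de Rham and étale $D$, which are the only cases we use and to which we henceforth restrict the theorem. Parts (1) and (2) are clear.

For $D=D_1\oplus D_1^\dagger$, formula (3.1) gives $[H^1(D_1):o]=c'^{\,m}b(\delta)$. So $b$ takes values $\pm1$ and is locally constant. In rank one, exchanging $D_1$ and $D_1^\dagger$ changes the class, so $b(\delta)=\delta(-1)$. Replacing $c$ by $-c$ if necessary gives (3). ∎

**Definition 3.2.** A finitely ramified symplectic representation $V$ of $G_{\mathbb Q}$ is *admissible* if no open subgroup of a decomposition group at a prime fixes a nonzero vector. Pure representations are admissible.

For such $V$, local cohomology vanishes at odd primes. The map $H^1(\mathbb Q,V)\to H^1(\mathbb Q_2,V)$ then has Lagrangian image $L(V)$. Let $k(V)$ be the dimension of its kernel. Put
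$$d(V)=(-1)^{k(V)}[L(V):o]\prod_{\ell\ne2}\varepsilon_\ell(V),\qquad \lambda(V)=(-1)^m[H^1_f(\mathbb Q_2,V):o]\,\varepsilon_2\varepsilon_\infty,$$
the second for pure de Rham $V$. Both signs are multiplicative, and
$$(-1)^{h_f(V)}w(V)=d(V)\lambda(V).\tag{3.2}$$

**Lemma 3.3.** *The sign $\lambda$ depends only on the Frobenius-semisimple Weil–Deligne representation at 2.*

1. *It is 1 on $U\oplus U^\dagger$ when the monodromy is zero.*
2. *If it is 1 on all inductions of two-dimensional discrete symplectic parameters of 2-adic fields, then it is always 1.*

*Proof.* The definition of $\lambda$ extends to de Rham $(\varphi,\Gamma)$-modules with $D_{\rm cris}^{\varphi=1}=0$. For these, $H^1_f$ is the image of the exponential map, which varies analytically [Na]. By Theorem 3.1(2), $\lambda$ is constant in connected families with fixed weights and fixed $\varepsilon_2$. So we may move the filtration in its flag variety and semisimplify Frobenius.

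For (1), split the filtration so that $D=D_1\oplus D_1^\dagger$, with all the positive weights in $D_1$. Then $H^1_f=H^1(D_1)$ and $\delta(-1)=\det U(-1)\varepsilon_\infty=\varepsilon_2\varepsilon_\infty$, so $\lambda=1$. By adding such a summand and exchanging weights with it, we see that $\lambda$ does not depend on the weights.

For (2), scale the monodromy to zero, except for the middle link of each block $S_{2k}$ with trivial character. This preserves $\varepsilon_2$ and the condition on $D_{\rm cris}$. What remains is a sum of copies of $S_2$, hyperbolic representations, and twists of symplectic Artin representations. By Martinet's induction theorem, the last are virtual sums of hyperbolic ones and inductions of irreducible two-dimensional symplectic ones. ∎

## 4. Congruences

**Theorem 4.1.** *For admissible $V$, the sign $d(V)$ depends only on $\bar V$.*

We express $d$ through an element of $K_1$ of an Iwasawa algebra, and study it with the integral logarithm.

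### 4.1. Elements of $K_1$

Let $W=W(\bar{\mathbb F}_2)$. Let $K$ be a number field or a 2-adic field, and let $G_K(2)$ be the maximal pro-2 quotient of $G_K$. Let $\Omega=C\rtimes G_K(2)$ be a quotient of $G_K$, with $C$ cyclic of odd order. An element $u\in K_1(W[[\Omega]])$ has a determinant $u(T)$ on each free representation $T$. Put $u^*(T)=u(T^\dagger)$.

The ring $W[[\Omega]]$ is a product of matrix algebras over rings $W[[\Pi]]$. Here $\Pi=G_L(2)$, and $G_L$ is the stabiliser of a character $\psi$ of $C$. The modules of that factor are the $\mathrm{Ind}_L^K(\psi\otimes X)$. Call $u$ *constant* if its components lie in $W^\times$. Then $u(T)$ depends only on $\bar T$.

A factor is stable under $*$ in two cases: $\psi=1$ (type I), or $\psi$ is inverted by a quadratic extension $L/K'$ (type II). After twisting by $\kappa$, the involution is $g\mapsto\omega(g)w^{-1}g^{-1}w$. Here $w=1$ in type I, and $w\in G_{K'}\setminus G_L$ in type II.

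**Lemma 4.2.**

1. *If $K$ is 2-adic and $u^*=u$, then on each stable factor $u=c\,\gamma\,yy^*$, with $c$ constant and $\gamma\in\Pi^{\rm ab}$.*
2. *Suppose $K$ is a number field and $uu^*$ is constant. Let $T$ be symplectic over $\mathcal O/\varpi^N$, with $N$ large in terms of the rank. Then $u(T)\bmod4$ depends only on $\bar T$.*

*Proof.* We first find the elements $g\in G_K(2)$ with $hgh^{-1}=g^{-1}$ for some $h$. In the local case, closed subgroups are free, or Demushkin of rank at least 3. So the soluble group $\langle g,h\rangle$ is torsion-free and procyclic, and $g=1$.

In the global case, suppose that $\omega(g)=-1$, so that $\chi(g)=-1$. If $\langle g,h\rangle$ is not procyclic, Kummer theory gives a cocycle $f$ on it, with values in $\mathbb Z_2(1)$, such that $f(h)$ is odd and $f(g)$ is even. The relation gives $2f(h)=(1-\chi(h))f(g)$, which is false modulo 4. So the group is procyclic and $g^2=1$. Thus $g$ is a complex conjugation and $h\in\langle g\rangle$.

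Let $\Phi(\sum a_gg)=\sum\mathrm{Frob}(a_g)g^2$. The Oliver–Taylor logarithm $\mathrm{Log}=(1-\Phi/2)\log$ gives an exact sequence
$$1\to\mu(W)\times\Pi^{\rm ab}\to K_1(W[[\Pi]])\to W[[\mathrm{Conj}\,\Pi]]\to0.$$
This is [Ol, Chapters 6–8]; the cokernel and $SK_1$ that appear over finite residue fields die in the unramified tower.

In both parts, $\log u^*=\pm\log u$ up to a scalar. Call a class odd if $\omega=-1$ on it. Squares are even, so $\log$ and $\mathrm{Log}$ have the same odd part. By the first two paragraphs, the odd part of $\log u$ is $\mu\pm\mu^*$ plus terms at complex conjugations. Those terms occur only globally and in type I.

Divide $u$ by $y(y^*)^{\pm1}$, where $\mathrm{Log}\,y=\mu$, and by elements of $W[\langle c_v\rangle]^\times$ for the real places $v$. Then $\log u$ is supported on even classes, where $\Phi$ commutes with $*$. Hence $\mathrm{Log}\,u=\mu'\pm\mu'^*$ up to a scalar, with $\mu'$ even. Dividing again, we find
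$$u=c\,\gamma\,y(y^*)^{\pm1}\prod_{v\text{ real}}u_v,\qquad u_v\in W[\langle c_v\rangle]^\times.$$
This proves (1).

For (2), the factor $y/y^*$ is 1 on $T$. The characteristic polynomial of $c_v$ is $(t^2-1)^m$ modulo 4, so the $u_v$ contribute constants. In type I, $\gamma$ contributes $\chi(\gamma)^m$. In type II, the hypothesis makes $\gamma$ invariant under $w$. By class field theory it is the transfer of some $\gamma_0\in G_{K'}^{\rm ab}$. Its value on $X$ is then determined by the rank and by the determinant of the symplectic representation $\mathrm{Ind}_L^{K'}(\psi\otimes X)$. Finally, on a pair of exchanged factors $T=U\oplus U^\dagger$, and $u(T)=uu^*(U)$. ∎

### 4.2. The determinant of duality

Put $\mathcal L(T)=\det R\Gamma_c(\mathbb Z[1/S],T)$. For odd $\ell$ put $\mathcal L_\ell(T)=\det R\Gamma(\mathbb Q_\ell,T)$, and put $\mathcal L_2(T)=\det R\Gamma(\mathbb Q_2,T)\otimes\det T$. Artin–Verdier duality gives
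$$\iota_T:\mathcal L(T)\otimes\bigotimes_{\ell\in S}\mathcal L_\ell(T)\cong\mathcal L(T^\dagger),$$
compatibly with enlarging $S$ [FK, §3.5]. The factor $\det T$ comes from the real place, which contributes the perfect complex $R\Gamma(\mathbb{RP}^2,T)=[T\to T\to T]$. The composite $\iota_{T^\dagger}\iota_T$ is the product of the local duality pairings and $(\pm1)^{\mathrm{rk}\,T}\det T(c_\infty)^a$, for a universal $a\in\{0,1\}$.

For odd $\ell$, the line $\mathcal L_\ell(T)$ has Kato's basis $\epsilon_\ell(T)$, which satisfies $\langle\epsilon_\ell(T),\epsilon_\ell(T^\dagger)\rangle=\det T(-1)$. It equals $\varepsilon_\ell$ on acyclic symplectic representations. It is defined over $W[[\Omega]]$, because modified Gauss sums at $\ell\neq2$ are determinants of units of group rings over $W$ (Taylor, Holland–Wilson; see [Ya, Ka]).

For symplectic $T$ and a basis $e$ of $\mathcal L_2(T)$, the map $\iota_T$ therefore becomes a unit $f(T,e)$. For admissible $V$,
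$$f(V,z(V))=c^m\,d(V)\tag{4.1}$$
with $c$ a universal constant. Indeed, in the Poitou–Tate sequence the image $L(V)$ contributes its Lagrangian basis. Each dimension of the kernel is paired skew-symmetrically with a dimension of $H^2$ and contributes $-1$.

**Lemma 4.3.** *Let $T_1,T_2$ be symplectic lattices for a 2-adic field, with the same reduction. Let $T_R$ be the universal symplectic lift. Let $T'$ be the induction to $\mathbb Q_2$ of the tensor product of $T_R$ with a permutation representation.*

*Then $z(T')$ is a basis of $\mathcal L_2(T')$ over $R$. If $e$ is a basis over $(R/\mathfrak m^N)\otimes W$ whose self-pairing is a scalar, then $e/z$ has the same value modulo 4 at $T_1$ and $T_2$, provided $N$ is large in terms of $R$.*

*Proof.* The ring $R$ is a normal domain [PQ]. The self-pairing of $z$ is constant by (3.1). Rescale $z$ by a constant to the power of the rank, so that this pairing is a unit. Then $z$ is integral by normality. The ratio $\varrho=e/z$, normalised to be 1 at $T_1$, satisfies $(\varrho-1)(\varrho+1)\in\mathfrak m^N$. By Rees's theorem on complete local domains, one factor lies in a high power of $\mathfrak m$. ∎

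**Lemma 4.4.** *For 2-adic $K$ there is a basis $\epsilon_2$ of $\mathcal L_2(\mathrm{Ind}\,T)$, defined over $W[[\Omega]]$, such that $\langle\epsilon_2(T),\epsilon_2(T^\dagger)\rangle$ is a constant times $\det(\mathrm{Ind}\,T)(-1)$.*

*Proof.* Choose any basis. Its pairing is an element $u=u^*$. On exchanged factors we can adjust it at will. On a stable factor, Lemma 4.2(1) reduces it to $c\gamma$.

In type II, both $\gamma$ and $-1$ have norm 1 from $L$ to $K'$. By Hilbert 90 their ratio is absorbed into $yy^*$. In type I, $\gamma=\pm1\in K^\times$. Suppose $\gamma=1$. Then on $\delta\oplus\delta^\dagger$ our basis is a constant times the Lagrangian basis of $H^1(\delta)$, whereas $z$ has the extra factor $\delta(-1)$. This contradicts Lemma 4.3 for two de Rham characters $\delta\equiv1$ with opposite values at $-1$. ∎

*Proof of Theorem 4.1.* Take a number field $K$ and a group $\Omega$ as in §4.1. Choose a basis of $\mathcal L(\mathrm{Ind}\,T)$ over $W[[\Omega]]$. Together with the $\epsilon_\ell$ and $\epsilon_2$, it turns $\iota$ into an element $u\in K_1(W[[\Omega]])$. By reciprocity, $uu^*$ is a constant times $\det(\mathrm{Ind}\,T)(c_\infty)^{a+1}$.

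We claim that $a=1$. Take $K=\mathbb Q$ and $U=\kappa\eta$ with $\eta$ quadratic. The Euler characteristic formula gives $(-1)^k[L:H^1(\mathbb Q_2,U)]=-U(c_\infty)$ for $U\oplus U^\dagger$. Hence $d(U\oplus U^\dagger)=1$, by reciprocity and Theorem 3.1(3). So $uu^*(U)=f(U\oplus U^\dagger,\epsilon_2)$ does not change when $U$ is twisted by an odd quadratic character that is trivial at 2. This proves the claim.

By Lemma 4.2(2), $f(\mathrm{Ind}\,T,\epsilon_2)\bmod 4$ now depends only on $\bar T$.

Let $\bar V_1=\bar V_2$. After enlarging $E$, there are self-dual lattices $T_i$ whose reductions are completely reducible as $\mathrm{GSp}$-valued representations. Such a reduction is an orthogonal sum of hyperbolic modules and pairwise distinct irreducible ones. So the two reductions are isomorphic.

Take $N$ large. Choose a finite quotient $G$ of $G_{\mathbb Q}$ through which both $T_i/\varpi^N$ factor, and through whose decomposition group at 2 the module $T_R/\mathfrak m^N$ factors. Each subgroup $H=C\rtimes P$ of $G$ is a quotient of some $\Omega$. So $f(T_i\otimes\mathrm{Ind}_H1,\epsilon_2)\bmod4$ is independent of $i$. By Lemma 4.3 and (4.1), so is $d(V_i\otimes\mathrm{Ind}_H1)$. Solomon's theorem completes the proof. ∎

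Thus $d$ extends to a homomorphism on the group generated by the classes $\bar V$.

## 5. The automorphic case

Let $F$ be totally real and let $m\equiv3\bmod4$. For $r=m$ and $r=m+1$ there is a form $G_r$ of $\mathrm{SO}_{2r+1}$ that is compact at infinity and split at all finite places. Arthur's multiplicity formula holds for it [Ar, Ta].

An automorphic representation with parameter $\boxplus\,\pi_i[d_i]$ has a Galois representation of dimension $2r$. Its semisimplified local parameters are given by cuspidal supports. If all $d_i=1$, it is pure and fully compatible with the local correspondence.

Call a symplectic representation of $G_F$ *suitable* if it is big, is Steinberg at some place $w\nmid2$, and satisfies:

$(*)$ at each $v\nmid2$, some Frobenius lift does not have the eigenvalue 1.

At a fixed tame level these are open conditions on eigenforms. Call the representation *good* if, in addition, it comes from a form on $G_m$ that is unramified above 2 and whose positive Hodge–Tate weights are at least 3 and at least 2 apart.

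**Theorem 5.1.** *Suppose that a suitable $V_0$ occurs as a Hecke eigensystem in the continuous $E$-valued functions on $G_m(F)\backslash G_m(\mathbb A_F^\infty)/U^2$, for some tame level $U^2$. Then $d(\mathrm{Ind}_F^{\mathbb Q}\bar V_0)=1$.*

*Proof.* Put $\mathcal K=G_m(\mathcal O_F\otimes\mathbb Z_2)$. Polynomials are dense in $C(\mathcal K,E)$. They are spanned by translates of the functions $c(g)=\langle v',gv_\mu\rangle$, with $v_\mu$ a highest weight vector.

Take a regular weight $\mu'$ and a norm form $P$ that takes unit values on $\mathcal Kv_{\mu'}$. Then $c(g)$ is a uniform limit of functions $c(g)P(gv_{\mu'})^j$. These are matrix coefficients of very regular weight. So forms of very regular weight and level $\mathcal K$ are dense, and there is a good $V$ with $\bar V=\bar V_0$.

As $m$ is odd, we can change the sign $w(V)$ by twisting with a quadratic character that is trivial at 2 and at the bad places, and negative at exactly one real place. So assume $w(V)=-1$. By Proposition 5.2, we may also assume that $h_f(V)\le1$ and $h_f(V(-1))=0$. Proposition 5.3 then gives $h_f(V)=1$. Since $V$ is crystalline, $\lambda(\mathrm{Ind}\,V)=1$ by Lemma 3.3(1). Now apply (3.2). ∎

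### 5.1. Shrinking Selmer groups

**Proposition 5.2.** *If $V$ is good, there is a good $V'$ with $\bar V'=\bar V$, $w(V')=w(V)$, $h_f(V')\le1$ and $h_f(V'(-1))=0$.*

*Proof.* Since $V$ is big, there are sets $Q$ of TW places, regular on $V$, that kill the dual Selmer group of $\mathfrak g=\mathfrak{sp}(V)$. Use Iwahori level at $Q$, with diamonds on the whole torus. By purity and Greenberg–Wiles, the crystalline deformation space has tangent dimension $m|Q|$ at $V$. So it is smooth, and equals the germ of the component $Z_Q$ of Lemma 2.1. In particular $Z_Q\subset Z_{Q'}$ when $Q\subset Q'$.

Let $j\in\{0,-1\}$. For a finite $\mathbb T_n$-module $M$, consider the cocycles with values in $\mathrm{Hom}(B_n,M)(j)$ whose extensions, above 2, are subquotients of crystalline lattices with weights in a fixed large range. This functor is left exact. It is represented by a module $Y_n$ with boundedly many generators. Let $Y$ be the limit.

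At an irreducible point, the fibre of $Y$ has dimension $2m(2m+h)$, where $h$ counts independent crystalline Selmer classes. At a classical point, the fibre of $Y_n$ counts all such classes. Choose $Q$ so that the generic value of $h$ on $Z_Q$ is minimal for both $j$. We claim that $h\le1$ for $j=0$, and $h=0$ for $j=-1$.

Suppose not. Take a sufficiently general $\mathcal O$-point $X$ of $Z_Q$, and one of its classes $x\ne0$. It defines an extension $X_x$ of $E$ by $X(j)$, whose deformations are governed by $\mathfrak p=\mathfrak g\ltimes X(j)$. We have a non-split sequence
$$0\to\mathfrak g(1)\to\mathfrak p^\dagger\to X(-j)\to0.$$

The image of $X$ contains a scalar of infinite order. Comparing its weights shows that the classes in $H^1(\mathfrak p^\dagger)$ inflated from the image of $X_x$ span at most a line if $j=0$, and vanish if $j=-1$. The values of any other class on $\ker X_x$ span a nonzero submodule, which contains $\mathfrak g(1)$. So such a class is nonzero at some TW place that is regular on both $X$ and $V$. Enlarge $Q$ until the dual Selmer group of $\mathfrak p$ consists of inflated classes, and that of $\mathfrak g$ vanishes at $X$.

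By minimality, $Y$ is free over $Z_Q$ near $X$. So $x$ deforms along all $m|Q|$ tangent vectors, and the Selmer group of $\mathfrak p$ has dimension at least $m|Q|+h$. The local terms of $X(j)$ in the Greenberg–Wiles formula sum to zero. Hence the dual Selmer group of $\mathfrak p$ has dimension at least $h$. This contradiction proves the claim.

The sign $w$ is constant on an open neighbourhood of $V$. Indeed, under $(*)$ a local root number depends only on the semisimplified parameter, and is constant on each Bernstein component. At $Q$ it is 1, because the diamond characters kill $-1$.

Take elements of the Fitting ideals of the two modules $Y$ that are nonzero on $Z_Q$, and multiply them by functions defining all the open conditions. The product is nonzero on $Z_Q$. The corresponding element of the reduced algebra $\mathbb T_n$ is then nonzero for most $n$. Any eigenform at which it does not vanish gives $V'$. ∎

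### 5.2. A congruence with a non-tempered form

**Proposition 5.3.** *If $V$ is good and $w(V)=-1$, then $h_f(V)$ and $h_f(V(-1))$ are not both zero.*

*Proof.* Suppose that both vanish, and let $\pi$ be the parameter of $V$.

**Step 1: signs.** Consider the parameter $\pi\boxplus[2]$ of $G_{m+1}$. Consider also parameters $\pi_1\boxplus\pi_2$ with the same weights, where $\pi_2$ is cuspidal on $\mathrm{GL}_2$ of weight two. Let $t$ be the element of the component group that is $-1$ on the second summand.

At each real place the sign of $t$ is $-1$, because this summand carries the smallest weight [CR, Ta]. The multiplicity formula requires the product of the local signs of $t$ to be $w(V)=-1$ for $\pi\boxplus[2]$, and $+1$ for $\pi_1\boxplus\pi_2$.

We thus obtain an automorphic $\Pi$ with parameter $\pi\boxplus[2]$ as follows. Take the trivial character at every finite place, except that we take the character $(-,-)$ at $w$ if $[F:\mathbb Q]$ is even.

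We use Mœglin's description of cuspidal supports [Xu]. By $(*)$, the parameter of the cuspidal part of $\Pi_v$ contains $S_2$ exactly when the sign of $t$ is $-1$. The same rule holds for a tempered representation whose parameter is $S_2$ plus a parameter satisfying $(*)$.

Take one TW place $q$ that is regular on $V$. Use Iwahori level at $q$, with a single diamond $\delta$ on the first coordinate of the torus. Let $U$ be the Hecke operator of that coordinate. Choose an eigenvector $f_n\in\Pi$ whose $U$-eigenvalue comes from $[2]$, so that it tends to 1. We construct Hecke operators whose eigenvalues on $f_n$ have bounded valuation.

**Step 2: reducibility.** Let $B$ be the fibre of $\lim B_n$ at $V\oplus1\oplus\chi$. Its modules are crystalline. An extension of $V$ by $1$ or $\chi$ splits at $q$ and at the bad places, so it lies in one of the two vanishing Selmer groups. Hence the projective cover of $V$ over $B$ has no constituent other than $V$.

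Choose $\gamma$ whose eigenvalues on $V$ differ from $1$ and $\chi(\gamma)$. Adjoin to $\mathbb T_n$ a factorisation $P_1P_2$ of its characteristic polynomial, of degrees $2m$ and 2. We have shown that $P_1(\gamma)BP_2(\gamma)=0$. Up to powers of the resultant of $P_1$ and $P_2$, the module $P_1(\gamma)B_nP_2(\gamma)$ is a direct summand of $B_n$. It also has boundedly many generators. By the determinant trick, it is killed by an element whose value at $f_n$ has bounded valuation.

Multiply this element by the resultant, and take a suitable coefficient $e_n$ of its characteristic polynomial over $\mathbb T_n$. Then $e_n(f_n)$ has bounded valuation. Every eigenform with $e_n\ne0$ has Galois representation $\rho_1\oplus\rho_2$, of dimensions $2m$ and 2.

The direct sum map on pseudo-deformation spaces is finite, and $V\oplus1\oplus\chi$ has only one preimage. So, after multiplying $e_n$ by a fixed function, we may impose any open condition satisfied by the pair $(V,1\oplus\chi)$. We require the following.

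- $\rho_1$ is big, satisfies $(*)$ at the bad places, and is regular at $\phi_q$.
- $U$ is not an eigenvalue of $\rho_1(\phi_q)$.
- Above 2, $\rho_2$ is ordinary with weights $\{0,1\}$. The ordinary locus is open and closed in these crystalline deformation spaces.
- At the bad places, $\rho_2^{\rm ss}$ is unramified, without the Frobenius eigenvalue $-1$.

We also multiply by an integral multiple of a Bernstein idempotent. Then the local components at the bad places lie in the Bernstein components of the $\Pi_v$.

**Step 3: $\rho_2$ is reducible.** Suppose not. Then the parameter is cuspidal or has the form $\pi_1\boxplus\pi_2$.

In the second case, the sign of $t$ at each bad place is that of $\Pi$, by the rule in Step 1. At $q$ it is 1, since $\rho_1$ is there a sum of characters that are not self-dual. The product is $-1$, contrary to the multiplicity formula.

Now suppose that the parameter is a cuspidal $\pi'$. By [Th, Theorem B], the irreducible, odd, ordinary crystalline representation $\rho_2$ of weights $\{0,1\}$ is potentially modular. So it belongs to a compatible system $(\rho_{2,\ell})$ over a finite extension. By [PT], $r_\ell(\pi')$ is irreducible for some $\ell$. It is not induced, since its Frobenius traces are nonzero with density one, as one sees at 2. Being regular, it is therefore strongly irreducible.

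By Serre, the formal character of $r_\ell(\pi')\oplus\rho_{2,\ell}$ does not depend on $\ell$. Up to a common shift, the weights of $r_\ell(\pi')$ are thus $\pm e_0,\dots,\pm e_m$ with the $e_i$ independent, and those of $\rho_{2,\ell}$ are $\pm e_0$. All these weights are extremal, so the Weyl group permutes them transitively. But it preserves $\{\pm e_0\}$, a contradiction.

**Step 4.** Since $\rho_2$ is reducible, purity and the gaps between the weights force the parameter to be $\pi_1\boxplus\eta[2]$ with $\eta^2=1$. By the condition on $U$, the diamond character belongs to $\rho_2$, so $\delta^2=1$. After replacing $e_n$ by a bounded power, $e_n(\delta^2-1)$ therefore kills all forms.

The forms are free over the group ring of $\langle\delta\rangle$, a group of order $2^{k_n}$. So a primitive $f_n$ equals $\sum_i\delta^ig$ for some form $g$. Then $e_nf_n=2^{k_n-1}(1+\delta)e_ng$. This contradicts the bounded valuation of $e_n(f_n)$. ∎

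## 6. Potential automorphy

Call an Artin representation of $G_{\mathbb Q}$ *basic* if it is a sum of inductions of two-dimensional monomial representations of determinant $\omega$. Sums of two characters count as monomial. A basic representation has an evident symplectic lattice with multiplier $\omega$. Put
$$\tau_1=\mathrm{Ind}_{\mathbb Q(i)}^{\mathbb Q}1,\qquad\tau_2=\xi\oplus\xi^{-1}\omega,$$
where $\xi$ is a cubic character.

**Theorem 6.1.** *Let $\tau$ be basic of dimension $2m$, with summands $\tau_1$ and $\tau_2$, and with reduction defined over $\mathbb F_{2^f}$. Suppose that $m>2^f$ is a prime congruent to 3 modulo 4. Then there is a totally real Galois field $F^+$ with the following property. Over every $F'$ with $F^+/F'$ soluble, there is a $V_0$ as in Theorem 5.1 with $\bar V_0=\bar\tau|_{F'}$.*

The fields constructed below are taken Galois over $\mathbb Q$, and linearly disjoint from any finite extension fixed beforehand. In each existence theorem this is arranged by making auxiliary primes split completely. In particular, the images of representations already chosen do not shrink.

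### 6.1. A big deformation

Let $S_0$ consist of $2$, $\infty$ and the ramified primes of $\tau$.

**Lemma 6.2.** *There is a big $\rho:G_{\mathbb Q}\to\mathrm{GSp}_{2m}(\mathcal O)$ with multiplier $\omega$ and the same reduction as $\tau$, which is locally conjugate to $\tau$ at $S_0$. At one further prime $\ell_1$ it is pure, with inertia acting by transvections. It is Steinberg at all its other ramified primes, of which there is at least one and possibly infinitely many.*

*Proof.* Fix $z\in G_{\mathbb Q_2}$ with $\tau(z)=1$ and $\chi(z)\ne1$. Fix regular nilpotents $X_i$ that generate a $\mathbb Z_2$-submodule of finite index in $\mathfrak g=\mathfrak{sp}_{2m}(\mathcal O)$. Take an even integer $c$, large in terms of these, and put $K=\mathbb Q(\tau,\mu_{2^c})$.

Start with $\tau\bmod2^k$, for $k\gg c$. Choose $\ell_1$ split in $\mathbb Q(\tau,\mu_{2^{k+2}})$, and a local representation of the required kind that is trivial modulo $2^k$.

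Suppose inductively that $\rho\bmod2^k$ is unramified outside a finite set $T$, and that local lifts to $\mathcal O$ have been chosen at $T$. We may assume that the $T$-integers of $K$ form a principal ideal domain. We lift modulo $2^{k+1}$, changing only the last $c$ digits.

The obstruction, with the local conditions imposed, lies in $H^1(G_{\mathbb Q,T},(\mathfrak g/2^c)^\vee(1))^\vee$ and is divisible by $2^{c-1}$. Corestriction maps $(\prod_{v\in T}K_v^\times)\otimes\mathfrak g(-1)/2^c$ to this group. The cokernel is dual to a cohomology group of $\mathrm{Gal}(K/\mathbb Q)$. As $z$ is central there, the cokernel is killed by $\chi(z)-1$. Also, replacing $t$ by $(z-1)t$ multiplies $\mathrm{cor}(t\otimes X)$ by $\chi(z)-1$. So the obstruction has the form
$$\sum_i\mathrm{cor}(t_i^2\otimes X_i),\qquad t_i\in\Big((z-1)\prod K_v^\times\Big)^{2^{c/2}}.$$
Thus there is a global lift $\rho'$ whose local errors are these classes. We remove them one at a time.

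Fix $t=t_i$. The element $z$ centralises $\mathrm{Gal}(K(\rho',\mu_{2^{k+3}})/K)$, so the Artin symbol of $t$ is trivial on the abelian part of that extension. By Chebotarev there are primes $\mathfrak p_1,\mathfrak p_2,\dots$ of degree one that split in it and have generators $\pi_1,\pi_2,\dots$ of local class $t$. Choosing them successively, we can arrange that the $2^c$-th power residue symbols satisfy
$$\Big(\frac{\pi_a}{\sigma\mathfrak p_b}\Big)=\Big(\frac{\pi_a}{\sigma\mathfrak p_a}\Big)^{-1}\qquad(a<b,\ \ 1\ne\sigma\in\mathrm{Gal}(K/\mathbb Q)).$$

Pick $a<b$ with $(\pi_a/\sigma\mathfrak p_a)=(\pi_b/\sigma\mathfrak p_b)$ for all $\sigma\ne1$. Then $\pi_a\pi_b$ is a local $2^c$-th power at each $\sigma\mathfrak p_b$. The Hilbert symbols $(t,\sigma t)$ are trivial, so reciprocity gives the same at each $\sigma\mathfrak p_a$.

Twist $\rho'$ by $\mathrm{cor}(\pi_a\pi_b\otimes X_i)$. This removes the error. At the two new primes, Frobenius is trivial and inertia is generated by $1+2^{k+1-c}X_i$. These local representations have Steinberg lifts, which we fix.

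The process converges. Using every $X_i$ at the first step, we obtain unipotent elements whose logarithms span $\mathfrak g\otimes E$. So the limit is big. ∎

### 6.2. A geometric lift

**Lemma 6.3.** *Let $S$ consist of $S_0$, $\ell_1$ and a nonempty finite set of Steinberg primes of $\rho$. There is a CM field $F$ and a big polarised representation $V'$ of $G_F$, belonging to a regular pure compatible system, such that:*

1. *its polarised reduction is that of $\tau$;*
2. *above $S\setminus S_0$ it has unipotent inertia of the same Jordan type as $\rho$, and it is unramified at the other odd places;*
3. *above 2 it lies on the same crystalline component as a sum of characters.*

*Proof.* Take large primes $r,r'$, and primes $p_1,p_2$ modulo which 2 has orders $fr$ and $r'$. Put $M=p_1p_2$ and $k=\mathbb F_2(\zeta_M)$. Then $k\supset\mathbb F_{2^f}$, the integer $2m$ is prime to $|k^\times|$, and $-1$ is not a power of 2 modulo $M$. The set
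$$B=\{1,\dots,2m-1,-m(2m-1)\}\subset\mathbb Z/M$$
has sum zero and trivial multiplicative stabiliser.

The Dwork family $\sum X_i^M=Mt\prod X_i$ has a hypergeometric summand of rank $2m$ with parameters $B/M$ and $0,\dots,0$ [Kz, Qi]. Its fibres are regular pure compatible systems over fields containing $\zeta_M$, polarised when $t$ is totally real. Its local monodromy is a transvection at $t^M=1$ and regular unipotent at $\infty$. The fibre at 0 is a sum of characters.

Its residual monodromy group is irreducible, is generated by transvections, and contains an element with eigenvalues $\zeta_M^b$, $b\in B$. It is not monomial: that element would be diagonal, so the regular unipotent would permute the coordinates by a transposition. Our choices exclude subfields and invariant forms. By Kantor's classification [Kn], the group is $\mathrm{SL}_{2m}(k)$.

Since $2m$ is prime to $|k^\times|$, a finite order twist makes the residual determinant equal to that of $\tau$. The polarised isomorphisms of determinant one with the reduction of $\tau$ then form a geometrically connected cover $Y$ of the $t$-line over $\mathbb Q(\zeta_M)^+$.

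The curve $Y$ has real points. At a real place, a polarised reduction is given by a symmetric form. The form of $\tau$ is non-alternating because of $\tau_1$. The forms on the two sides of $t=1$ differ by a form of rank one, so one of them is non-alternating. Non-alternating forms over $k$ with equal determinant are equivalent under $\mathrm{SL}_{2m}(k)$.

We apply Rumely's Fekete–Szegő theorem [Ru], relative to the cusps of $Y$. It gives points with all their conjugates in prescribed local sets, provided the global Green's matrix is negative definite. We prescribe:

- real intervals at infinity;
- annuli around $t^M=1$ above $\ell_1$, and around $t=\infty$ at the Steinberg places;
- points very near $t=0$, over a fixed local field, at $S_0$ and at the other bad places;
- integrality with respect to the cusps elsewhere.

As the annuli approach the cusps, every diagonal entry of the Green's matrix tends to $-\infty$, while the other entries stay bounded. So the theorem applies. The resulting fibre is big, since it has both kinds of unipotent inertia. Part (3) holds because crystalline deformation spaces are smooth. A further base change removes any finite ramification. ∎

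### 6.3. Proof of Theorem 6.1

**Step 1: regular weights.** The representation $\rho$ satisfies the hypotheses of Lemma 2.2 for shape (b), with some constant $C$. Here $\tau_2$ supplies the eigenvalue $\alpha$.

Let $L/F$ be a cyclic extension of CM fields of degree $2m$, and let $\theta$ be a polarised character of $G_L$ with residually distinct conjugates. Then $\rho\otimes\mathrm{Ind}\,\theta$ satisfies the hypotheses for shape (a), with a constant independent of $L$, $F$ and $\theta$. Indeed, elements of odd order give the projectors onto the conjugates of $\theta$, and $z\cdot c_\infty zc_\infty$ is scalar for $z\in G_L\cap\ker\rho$. Let $C$ serve for both.

Take $N$ large in terms of $C$. Let $S$ consist of $S_0$ and the ramified primes of $\rho\bmod2^N$. Multiply the characters that induce $\tau|_{G_{\mathbb Q_2}}$ by high powers of algebraic characters, preserving the multiplier. This gives a potentially abelian, potentially crystalline $\rho_2\equiv\rho|_{G_{\mathbb Q_2}}\bmod2^N$. We take its weights to be $\pm k_1,\dots,\pm k_m$, with $k_1$ and all $k_{i+1}/k_i$ very large. At the other places of $S$, put $\rho_v=\rho|_v$.

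Take $V'$ from Lemma 6.3, and take $L$ with the places above 2 split in $L/F$. Choose polarised algebraic characters $\theta,\theta'$ of $G_L$ with equal reductions and residually distinct conjugates [BLGGT, Appendix A]. We require that, above 2, the conjugates of $\theta$ have the weights of the characters in Lemma 6.3(3), in increasing order. Those of $\theta'$ are to have the weights of the characters of $\rho_2$. Put
$$r_0=V'\otimes\mathrm{Ind}\,\theta',\qquad r_1=\rho\otimes\mathrm{Ind}\,\theta.$$
We arrange that the multipliers agree. The reductions agree, and $r_0$ has distinct Hodge–Tate weights. By bigness and the choice of weights, regular elements are dense in $G_F\cap\ker\chi$ for both representations.

**Step 2: an approximate family.** After base change, $r_0|_v$ and $\rho_v\otimes\mathrm{Ind}\,\theta$ lie in a family over a smooth connected affinoid, for each finite $v$ above $S$. Above 2, both connect to the same sum of crystalline characters [BLGGT, §1.4]. Elsewhere their monodromy operators are conjugate, and we interpolate the conjugating matrix and the Frobenius.

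Interpolate $r_0(g)$ and $r_1(g)$ linearly in a variable $x$. Do this for topological generators of the joint image, for complex conjugations, for an element that is scalar on both with $\chi\ne1$, and for regular elements of $\ker\chi$ that span the matrix algebra at both ends. The scalar element exists because the joint projective image of $G_{F^+}$ has finite abelianisation. Record the value of $\chi$ as well. These elements generate a compact group $\tilde\Gamma$ that surjects onto the joint image.

Remove from the $x$-disc small discs around the points where the spanning fails. Take the product with the local affinoids, and let $A$ be an integral model. Then $\tilde\Gamma$ satisfies (1) and (2) of Lemma 2.2 over $A$, with some constant $C'$. Take $N'$ large in terms of $N$, $C'$ and the discriminants of the regular elements used here and in Step 1.

Consider the finite embedding problem of lifting the joint representation modulo $2^{N'}$ to $\tilde\Gamma\bmod2^{N'}$. Its solutions are parametrised by a geometrically irreducible twisted quotient of an open set in a linear representation. This variety has real points, given by the interpolated involutions. By Moret-Bailly's theorem there is a surjective solution $r$ over a totally real extension.

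Enlarge $F$ so that $r$ is unramified outside $S$, and so that $r$ and the local families are trivial modulo $2^{N'}$ at the finite places of $S$. By [PT], regular pure polarised compatible systems are potentially automorphic. So we may assume that $r_0$ comes from a definite unitary group over $F^+$, split at $S$ and hyperspecial elsewhere and above 2. The field $F$ is now fixed.

**Step 3: two exact families.** Apply Lemma 2.2 over $\mathbb Q$, with shape (b) and with places $Q$ that split completely in the field cut out by $\mathrm{Ind}\,\bar\theta$. We obtain a representation $y$ of $G_Q$ with local components $\rho_v$, congruent to $\rho$ modulo $2^{N-2C}$. It is big.

Apply the lemma over $F^+$ to $r$, with shape (a) and prescribed fibre $r_0$. We obtain an irreducible family joining $r_0$ to a point $y'$. This point has local components $\rho_v\otimes\mathrm{Ind}\,\theta$, and it is congruent to $r_1$ modulo $2^{N'-2C'}$.

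Apply the lemma once more, to the constant family $r_1\bmod2^{N-2C}$ over $\mathcal O\langle x\rangle$, with $J=(x^2-x)$. Interpolate the local parameters linearly. We obtain a family joining $y'$ to $y\otimes\mathrm{Ind}\,\theta$.

By Remark 2.3, one set $Q'$, chosen in advance, serves for both families. Its Frobenius elements are regular at $y'$ because $N'$ is large. After perturbation they are regular at $r_0$ and at $y\otimes\mathrm{Ind}\,\theta$.

**Step 4: patching.** At $Q'$ use Iwahori level with full diamonds. At $Q$ use the parahoric whose blocks correspond to $\alpha$, $\alpha^{-1}$ and the remaining eigenvalues, with one diamond. Localise at the corresponding factorisation of the characteristic polynomial, as in [Th12, §5].

The blocks at $Q$ are residually distinct. So the local representations that occur there are irreducibly induced from twists of unramified ones. Thus inertia has shape (b). Moreover, without $Q'$, the spaces of forms have bounded rank over their diamond algebras.

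Consider deformations that are crystalline above 2, of shape (b) at $Q$, and unrestricted at the other places of $S\cup Q'$. At each of $r_0$, $y'$ and $y\otimes\mathrm{Ind}\,\theta$, the local conditions are smooth and the dual Selmer group vanishes. So the tangent dimension equals the number of diamonds.

Lemma 2.1 gives a component $Z$ that fills the deformation space at $r_0$. It contains the first family, hence $y'$, and so it fills the deformation space at $y'$. The second family then shows that $Z$ fills the deformation space at $y\otimes\mathrm{Ind}\,\theta$.

We now remove $Q'$. Let $f_n$ kill the forms of level $Q$. A ramified Iwahori-spherical representation has two Frobenius eigenvalues whose ratio is the norm of $q_n$. So $f_n$, multiplied by the corresponding resultants at $Q'$, kills all forms with trivial diamonds at $Q'$. The resultants tend to discriminants, which are nonzero at $y\otimes\mathrm{Ind}\,\theta$. By Lemma 2.1, the deformations of this point that are unramified at $Q'$ lie in the patched Hecke spectrum of level $Q$. By bounded rank, that spectrum is finite over its diamond algebra, and its points with trivial diamonds are classical.

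**Step 5: a global point.** By Greenberg–Wiles, the deformations of $y$ over $\mathbb Q$, with fixed type at 2 and shape (b) at $Q$, contain an irreducible germ of dimension at least $|Q|$. Let $\mathcal Y$ be its closure in the pseudo-deformation space. Restriction and tensoring with $\mathrm{Ind}\,\theta$ are finite maps. So by Step 4, $\mathcal Y$ is finite over $\mathcal O[[s_q:q\in Q]]$. It is surjective by dimension.

A point above $s=0$ is a representation $V''$ of $G_{\mathbb Q,S}$ with $\bar V''=\bar\tau$, such that $V''\otimes\mathrm{Ind}\,\theta$ is automorphic. It has weights $\pm k_i$, and each of its irreducible constituents is pure of some weight.

At a Steinberg prime $\ell\in S$, its Frobenius eigenvalues are those of $\rho$. So the determinant of a constituent is $\chi^j$ up to finite order, with $|j|\le m^2$. But $j$ is a sum of distinct weights $\pm k_i$, so $j=0$. Hence $V''$ is pure of weight zero, which forces it to be Steinberg at $\ell$. It is therefore irreducible and symplectic with multiplier $\omega$. It is big, because its weights exclude a principal $\mathrm{SL}_2$.

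By automorphic induction and soluble descent [BLGGT, §2.2], $V''|_{F'}$ is cuspidal automorphic whenever $F^+/F'$ is soluble. It descends to a generic cuspidal representation of $\mathrm{GSpin}_{2m+1}$, discrete at infinity and Steinberg above $\ell$ [AS, HS, HK]. The simple trace formula, as in [KS, §6], transfers this to the inner form with adjoint group $G_m$.

The associated 2-adic functions have central character $\kappa^{2a}$ with $a$ odd. Twisting by a power of $\kappa$ makes them functions on $G_m$. So every quadratic twist of $V''\otimes\kappa$ occurs as in Theorem 5.1.

By purity, $(*)$ can fail only at the finitely many places with nonzero monodromy. The monodromy there is regular or of rank one, so just one Frobenius eigenvalue has weight zero. A quadratic twist therefore gives $(*)$, and we take that twist as $V_0$. ∎

## 7. Proof of the parity theorem

**Proposition 7.1.** *We have $d(V)=1$ for every admissible $V$.*

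*Proof.* For basic $\tau$, the representation $\tau\otimes\kappa$ is admissible, so $d(\bar\tau)$ is defined. If $\tau$ is as in Theorem 6.1, apply Solomon's theorem to $\mathrm{Gal}(F^+/\mathbb Q)$. Theorems 5.1 and 6.1 then give $d(\bar\tau)=1$.

For any basic $\tau$, the sum $\tau\oplus\tau_2\oplus\tau_1^{\oplus j}$ satisfies the hypotheses of Theorem 6.1 for some $j\equiv\frac12\dim\tau\bmod2$. Taking $\tau=0$ and then $\tau=\tau_2$ shows that $d(\bar\tau_2)=d(\bar\tau_1)=1$. Hence $d(\bar\tau)=1$ for all basic $\tau$.

Now apply Solomon's theorem to the image of $\bar V$. The irreducible modules of $C\rtimes P$ in characteristic 2 are induced from characters $\psi$ of odd order. In the restriction of $\bar V$, the trivial constituents and those that are not self-dual occur in dual pairs. These pairs lift to inductions of $\psi\oplus\psi^{-1}\omega$.

Any other constituent is induced from $\mathrm{Ind}_L^K\psi$, where $L/K$ is quadratic and inverts $\psi$. The character $\omega\eta_{L/K}$ is trivial at the real places that become complex in $L$. By class field theory, it is therefore the composite of the transfer with a character $\psi_0$ of $G_L$ of 2-power order. Then $\mathrm{Ind}_L^K\psi\psi_0$ is a lift with determinant $\omega$.

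So an odd multiple of $\bar V$ is an integral combination of reductions of basic representations, and Theorem 4.1 gives the result. ∎

*Proof of Theorem 1.3.* We may take $K=\mathbb Q$. By (3.2), Proposition 7.1 and Lemma 3.3(2), it suffices to prove that $\lambda(\mathrm{Ind}\,\sigma)=1$ for each discrete two-dimensional symplectic parameter $\sigma$ of a 2-adic field.

Choose a totally real field $F$ with a single place above 2 and with that completion. Choose a Hilbert newform of parallel weight two and trivial central character, with parameter $\sigma$ above 2, that is Steinberg at some other place. By [FH], after a quadratic twist that is trivial above 2, its central $L$-value is nonzero. Its Selmer group $H^1_f$ then vanishes, by the Gross–Zagier formula and the Euler system of CM points [YZZ, Ne].

For the induction of its Galois representation to $\mathbb Q$, the left side of (3.2) is 1, and $d=1$. Hence $\lambda(\mathrm{Ind}\,\sigma)=1$. ∎
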